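\documentclass[reqno, 11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{observation}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\les}{\lesssim}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}

\title[The Profile of the First Singularity]{A Positive Multiplier for the Focusing Wave Equation and the Profile of the First Singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For the focusing semilinear wave equation in any dimension, we construct a monotone quantity whose weight extends outside the light cone. It shows that, for all powers up to and somewhat beyond the conformal one, every first singularity of every finite energy solution has the ODE profile. The same is true wherever the blow-up surface has a spacelike tangent plane. We also prove that, for all powers up to the energy-critical one, the only self-similar profiles which are regular on the whole space are the constants.
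\end{abstract}

\maketitle

\section{Introduction}

This paper contains two classification results for real-valued solutions of the focusing wave equation on $\R^{d+1}$, $d \geq 2$:
\begin{equation}\label{nlw}
u_{tt}-\Delta u=|u|^{p-1}u,\quad u(0)=u_0,\quad u_t(0)=u_1.
\end{equation}
Both come from one explicit multiplier.

Beceanu and Soffer \cite{BeSo} studied (\ref{nlw}) for $d=3$. Using the positivity of the fundamental solution, they obtained comparison criteria that decide between global existence and blow-up for classes of large data. Here we ask what a solution looks like when it does blow up. The positivity we use is that of a quadratic form, so there is no restriction on the dimension or on the sign, size, or symmetry of the data.

Let
$$
a=\frac 2{p-1},\quad \kappa=(a(a+1))^{\frac 1{p-1}},\quad p_c=1+\frac 4{d-1},\quad p_S=1+\frac 4{d-2},
$$
with $p_S=\infty$ if $d=2$. Thus $p_c$ is the conformal ($\dot H^{1/2}$-critical) power and $p_S$ is the energy-critical power. Equation (\ref{nlw}) has the ODE blow-up solution $\kappa(-t)^{-a}$, as well as its Lorentz transforms
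$$
\Psi_v(t,x)=\kappa(1-|v|^2)^{a/2}(v\cdot x-t)^{-a},\quad |v|<1.
$$

\subsection{The blow-up profile}

Let $1<p<p_S$ and $(u_0,u_1)\in H^1_{loc}\times L^2_{loc}$. The maximal solution is either global or defined on a set $\{0\leq t<T(x)\}$, where $T$ is $1$-Lipschitz. The graph of $T$ is the \emph{blow-up surface}. A point $x_0$ is \emph{non-characteristic} if $T(x)\geq T(x_0)-\delta|x-x_0|$ for some $\delta<1$. For data in $H^1\times L^2$, $T$ attains its minimum. The minimum points are the \emph{first singularities} of $u$.

We briefly review what is known. Blow-up for negative energy data goes back to \cite{Lev}. For $d\leq3$, Caffarelli and Friedman \cite{CaFr} proved ODE behavior under hypotheses which make the solution positive and increasing. Following \cite{AnMe}, Merle and Zaag \cite{MeZa1}, \cite{MeZa2} showed that for $p\leq p_c$ all solutions blow up at the ODE \emph{rate} at non-characteristic points. For bounds in the range $p_c<p<p_S$, see \cite{KSV}, \cite{HaZa}, and the conditional result \cite{Kaa}.

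The \emph{profile} is less well understood. In dimension one it is always $\pm\Psi_v$ at non-characteristic points \cite{MeZa3}. In higher dimensions, numerical simulations \cite{BCT} show ODE blow-up, and this behavior is known to be stable \cite{MeZa4}, \cite{MeZa5}, \cite{DoSc}, \cite{Ost}, \cite{KaLi}. The stability theorems assume that the solution is already close to an ODE-type solution.

There is a real obstacle to a general statement. The Lyapunov functional of \cite{AnMe} lives inside the backward light cone, and for $d\geq2$ its critical points have not been classified. For $d=p=3$ there are infinitely many radial ones \cite{BBMW}. Moreover, \cite{MeZa6} constructs a solution in dimension two with non-characteristic points at which the profile is not $\pm\Psi_v$.

We prove that such profiles never describe a first singularity.

\begin{theorem}[Main result]\label{main}
For each $d\geq2$ there exists $p_*(d)\in(p_c,p_S)$ such that the following holds for $1<p<p_*(d)$. Let $u$ be a maximal solution of (\ref{nlw}), with data in $H^1_{loc}\times L^2_{loc}$, which is not global. Suppose that for some $x_0,v\in\R^d$ with $|v|<1$
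\begin{equation}\label{support}
T(x)\geq T(x_0)+v\cdot(x-x_0)-o(|x-x_0|)\quad\text{as }x\to x_0.
\end{equation}
Set $u^\lambda(t,x)=\lambda^au(T(x_0)+\lambda t,x_0+\lambda x)$. Then, for one choice of sign and for every $R$ with $R|v|<1$,
\begin{equation}\label{profile}
\lim_{\lambda\to0}\big\|(u^\lambda,u^\lambda_t)(-1)\mp(\Psi_v,\partial_t\Psi_v)(-1)\big\|_{H^1\times L^2(|x|<R)}=0.
\end{equation}
Furthermore, $T$ is differentiable at $x_0$ and $\nabla T(x_0)=v$.
\end{theorem}

Condition (\ref{support}) holds with $v=0$ at each local minimum of $T$. By Rademacher's theorem, it also holds at almost every non-characteristic point.

\begin{corollary}\label{first}
Let $1<p<p_*(d)$; in particular, let $p\leq p_c$. If $x_0$ is a first singularity, or any local minimum of $T$, then
$$
(T(x_0)-t)^a\,u\big(t,x_0+(T(x_0)-t)y\big)\longrightarrow\pm\kappa\quad\text{in }H^1_{loc}(\R^d_y)
$$
as $t\to T(x_0)$. At almost every non-characteristic point $x_0$, the profile is $\pm\Psi_{\nabla T(x_0)}$.
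\end{corollary}

This is the analogue for (\ref{nlw}) of the theorem of Giga and Kohn \cite{GiKo1}, \cite{GiKo2} on the semilinear heat equation. For $p<p_c$, it also supplies the starting point of the perturbative theory in \cite{MeZa4}, \cite{MeZa5}, according to which non-characteristic points with profile $\pm\Psi_v$ form an open set on which $T$ is $C^1$.

\begin{observation}
By the example of \cite{MeZa6}, one cannot replace (\ref{support}) with the assumption that $x_0$ is non-characteristic. Corollary \ref{first} is false for $d=3$, $p=p_S$, because of the solutions in \cite{KST}. We do not settle the intermediate range $p_*(d)\leq p<p_S$, nor do we give a numerical value for $p_*(d)$. The restriction comes from Lemma \ref{positive}.
\end{observation}

\subsection{Self-similar solutions}

For self-similar solutions we cover all powers up to the critical one. The function $(-t)^{-a}U(x/(-t))$ solves (\ref{nlw}) if and only if
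\begin{equation}\label{ss}
\Delta U-\sum_{i,j}y_iy_j\partial_i\partial_jU-2(a+1)\,y\cdot\nabla U-a(a+1)U+|U|^{p-1}U=0.
\end{equation}
This equation is elliptic for $|y|<1$ and hyperbolic for $|y|>1$.

\begin{theorem}[Liouville theorem]\label{liouville}
Let $1<p<\infty$ and $p\leq p_S$. If $U\in C^2(\R^d)$ solves (\ref{ss}), then $U\equiv0$ or $U\equiv\pm\kappa$.
\end{theorem}

No symmetry, sign, or growth condition is imposed. In particular, each nonconstant profile of \cite{BBMW} must break down outside the light cone.

\begin{observation}
The bound $p\leq p_S$ cannot be dropped. For $p=3$ it means $d\leq4$, while for every $d\geq5$ equation (\ref{ss}) has the solution
$$
U(y)=\frac{2\sqrt{2(d-1)(d-4)}}{d-4+3|y|^2},
$$
found in \cite{GlSc}. Other supercritical profiles are constructed in \cite{BMW} and \cite{DaDu}.
\end{observation}

We now describe the method. With $\tau$ the time remaining before blow-up, write $u=\kappa\tau^{-a}\phi$. We look for a vector field for which the energy identity, combined with the virial identity, contains only a quadratic form in $\partial\phi$. This forces a weighted divergence of the field to solve the equation linearized around the ODE solution. A suitable solution is generated by
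$$
\bigg(\int_0^{\pi/2}\big(\tau^2-|x|^2\sin^2\theta\big)_+^{\,a+1-d/2}\sin^d\theta\,d\theta\bigg)\partial_\tau,
$$
a superposition of weights carried by cones of all speeds $1/\sin\theta\geq1$. The corresponding form is nonnegative on self-similar functions, which gives Theorem \ref{liouville}. After we add a variable multiple of the scaling field, the form becomes positive definite, which gives Theorem \ref{main}.

Several ingredients are classical. The elimination of the potential energy by the virial identity underlies \cite{Lev}. Dividing by a positive solution is Jacobi's substitution. The relation between the functional of \cite{AnMe} and the scaling field is explained in \cite{KSV}. The overall scheme, a monotonicity formula together with a Pohozaev-type identity, is that of \cite{GiKo1}. The new element is the vector field.

Section \ref{notations} fixes the notation and recalls the local theory. In Section \ref{criteria} we construct the multipliers and prove their positivity. Theorem \ref{liouville} is proved in Section \ref{sec_ss} and Theorem \ref{main} in Section \ref{sec_main}.

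\section{Notations}\label{notations}

We write $f\les g$ for $f\leq Cg$. Unless otherwise stated, constants depend only on $d$ and $p$. Let
\begin{equation}\label{sigma}
\sigma=2a+2-d,\qquad b=\frac12-\frac1{p+1}=\frac1{d+\sigma}\in\Big(0,\frac12\Big).
\end{equation}
Then $p\leq p_S$ means $\sigma\geq0$ and $p\leq p_c$ means $\sigma\geq1$.

Equation (\ref{nlw}) is invariant under time reversal, and we mostly use a time variable $\tau$ which increases toward the past. We set
$$
H=\{\tau>0\},\quad \rho=|x|/\tau,\quad Y=\tau\partial_\tau+x\cdot\nabla,\quad \Box=\partial_\tau^2-\Delta.
$$
The spacetime gradient is $\partial$ and the spacetime divergence is $\dv$. For covectors, $|\xi|$ is the Euclidean norm and $\langle\xi,\zeta\rangle=\xi_0\zeta_0-\sum_{i=1}^d\xi_i\zeta_i$. Integrals without a differential are taken over spacetime. For any real $\gamma$, $w_+^\gamma$ equals $w^\gamma$ if $w>0$ and $0$ otherwise.

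\begin{definition}
A distributional solution $u\in H^1_{loc}\cap L^{p+1}_{loc}$ of (\ref{nlw}) on an open set $\Omega\subset\R^{d+1}$ is \emph{conservative} if, for each vector field $X=X^\nu\partial_\nu$ with coefficients in $C_c^\infty(\Omega)$,
\begin{equation}\label{stress}
S(u,X):=\int\langle\partial u,\partial X^\nu\rangle\partial_\nu u-\Big(\frac12\langle\partial u,\partial u\rangle+\frac{|u|^{p+1}}{p+1}\Big)\dv X=0.
\end{equation}
\end{definition}

This is the local conservation of energy and momentum. It is a Lorentz invariant property, which $C^2$ solutions have. Testing the equation against $\psi u$, with $\psi\in C_c^\infty(\Omega)$, gives the virial identity
\begin{equation}\label{virial}
V(u,\psi):=\int\langle\partial u,\partial(\psi u)\rangle+\psi|u|^{p+1}=0.
\end{equation}

For $1<p<p_S$ we use the following standard facts; see \cite{GiVe}, \cite{Kap}, and \cite[Section 2]{KSV}.

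i. Equation (\ref{nlw}) is locally well-posed in $H^1\times L^2$ and conserves energy. The lifespan is bounded below on bounded sets of data.

ii. If a solution exists on a compact interval $I$, then so do all solutions with sufficiently close data, and they depend continuously on the data in $C(I;H^1\times L^2)$.

iii. In a backward light cone, the solution is uniquely determined by its data on the base. The domain of the maximal solution is the union of the cones in which a solution exists.

These solutions are conservative. Indeed, by iii we may take compactly supported data. If the nonlinearity is replaced by globally Lipschitz truncations, then the approximate solutions have $\Box u\in L^2_{loc}$, so they satisfy the analogue of (\ref{stress}). They obey the estimates of the local theory uniformly, hence converge to $u$ at each time, weakly in $H^1\times L^2$ and strongly in $L^{p+1}$. Conservation of energy makes the first convergence strong, and (\ref{stress}) follows.

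\section{Positivity criteria for multipliers}\label{criteria}

To a vector field $X$ we associate the quadratic form
\begin{equation}\label{M}
M_X(\xi)=\langle\xi,\partial X^\nu\rangle\xi_\nu-b\,(\dv X)\langle\xi,\xi\rangle.
\end{equation}
If $u$ is conservative and $X$ is compactly supported, the potential energy cancels in $S(u,X)+V(u,\dv X)/(p+1)$, and we obtain
\begin{equation}\label{basic}
\int M_X(\partial u)=\frac1{2(p+1)}\int u^2\,\Box\dv X.
\end{equation}

We first use (\ref{basic}) to prove an auxiliary averaged bound. Let $s=\sigma/2$ if $\sigma>0$ and $s=1/2$ if $\sigma=0$.

\begin{lemma}\label{bound}
Let $\sigma\geq0$. There exist $c\geq4$ and $C_0$, depending only on $d$ and $p$, with the following property. Let $u$ be conservative on an open set containing $\Gamma=\{0<\tau\leq2h,\ |x|\leq c\tau\}$, and let
$$
\mathcal N=\int_{\Gamma\cap\{\tau\geq h\}}|\partial u|^2+|u|^{p+1}.
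$$
Then for $0<r\leq h/2$
\begin{equation}\label{boundeq}
r^{\sigma-1}\int_{r/2\leq\tau\leq2r,\ |x|\leq r}|\partial u|^2+|u|^{p+1}\leq C_0+C_h\,r^{\sigma-s}(1+\mathcal N).
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{bound}]
Let $\ell=2a+5$ and
$$
w=1-\frac{r^2+|x|^2}{c^2\tau^2},\qquad \chi=\tau^sw_+^\ell.
$$
On the support of $\chi$ we have $\tau\geq r/c$, $|x|\leq c\tau$, and
$$
\chi_\tau=\tau^{s-1}w^{\ell-1}\big(sw+2\ell(1-w)\big)\geq s\,\tau^{s-1}w^{\ell-1},\qquad |\nabla\chi|\leq\frac{2\ell}c\,\tau^{s-1}w^{\ell-1}.
$$
Fix $c\geq4$ so large that $|\nabla\chi|\leq b\chi_\tau$. Then
$$
M_{\chi\partial_\tau}(\partial u)=\chi_\tau\big((1-b)u_\tau^2+b|\nabla u|^2\big)-u_\tau\nabla\chi\cdot\nabla u\geq\frac b2\chi_\tau|\partial u|^2.
$$
Also, $|\Box\chi_\tau|\les\tau^{s-3}w_+^{\ell-3}$.

Cut $\chi$ off smoothly between $\tau=h$ and $\tau=2h$. Apply (\ref{basic}) with $X=\chi\partial_\tau$ and then (\ref{virial}) with $\psi=\chi_\tau$. The result is
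$$
\int_{\tau\leq h}\tau^{s-1}w_+^{\ell-1}\big(|\partial u|^2+|u|^{p+1}\big)\leq C\int_{\tau\leq h}\tau^{s-3}w_+^{\ell-3}u^2+C_h(1+\mathcal N).
$$
By Young's inequality, $(\tau w)^{-2}u^2\leq\epsilon|u|^{p+1}+C_\epsilon(\tau w)^{-2a-2}$. The first term is absorbed on the left. The second contributes at most
$$
C\int_{r/c}^h\tau^{s-\sigma-1}d\tau\leq Cr^{s-\sigma}+C_h.
$$
Since $w\geq1/2$ on the region in (\ref{boundeq}), the conclusion follows.
\end{proof}

Next we remove the right-hand side of (\ref{basic}). On subsets of $H$, write $u=\kappa\tau^{-a}\phi$. Equation (\ref{nlw}) becomes
\begin{equation}\label{phi}
\Box\phi-\frac{2a}\tau\phi_\tau=\frac{W'(\phi)}{\tau^2},\qquad W(\phi)=a(a+1)\Big(\frac{|\phi|^{p+1}}{p+1}-\frac{\phi^2}2\Big).
\end{equation}
Its linearization at $\phi=1$ is
\begin{equation}\label{lin}
\Box\psi-\frac{2a}\tau\psi_\tau=\frac{2a+2}{\tau^2}\psi.
\end{equation}
For a vector field $X$ and a function $\chi$, define
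$$
\psi_X=\tau^{2a+2}\dv(\tau^{-2a-2}X)
$$
and
\begin{equation}\label{J}
\begin{aligned}
J[\chi,\phi]=\tau^{-2a}\Big[&\langle\partial\phi,\partial\chi\rangle\Big(X\phi+\frac{2\psi_X\phi}{p+1}\Big)-(X\chi)\Big(\frac12\langle\partial\phi,\partial\phi\rangle+\frac{W(\phi)}{\tau^2}\Big)\\
&+\frac{\psi_X\phi^2}{2(p+1)}\Big(\Box\chi-\frac{2a}\tau\chi_\tau\Big)\Big].
\end{aligned}
\end{equation}
Note that $J$ is linear in $\chi$ and involves only derivatives of $\chi$.

\begin{lemma}\label{identity}
Let $X$ be smooth on $H$ and suppose that $\psi_X$ solves (\ref{lin}). If $u$ is conservative on $\Omega\subset H$ and $\chi\in C_c^\infty(\Omega)$, then
\begin{equation}\label{id}
\int\chi\,\tau^{-2a}M_X(\partial\phi)=-\int J[\chi,\phi].
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{identity}]
For a test vector field $Z$ and a test function $f$ one has
\begin{gather}
\int\tau^{-2a}\langle\partial\phi,\partial Z^\nu\rangle\partial_\nu\phi-\frac12\dv(\tau^{-2a}Z)\langle\partial\phi,\partial\phi\rangle-\dv(\tau^{-2a-2}Z)W(\phi)=0,\label{inner}\\
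\int\tau^{-2a}\langle\partial\phi,\partial(f\phi)\rangle+\tau^{-2a-2}f\phi W'(\phi)=0.\label{outer}
\end{gather}
Indeed, up to the factor $\kappa^2$, the left-hand sides equal $S(u,Z)+V(u,aZ^0/\tau)$ and $V(u,f)$. For arbitrary smooth $u$, this is seen by multiplying $|u|^{p-1}u-\Box u$ by $\kappa\tau^{-a}Z\phi=Zu+aZ^0u/\tau$, respectively by $fu$, and integrating by parts. It extends to $H^1\cap L^{p+1}$ by density.

Write $\psi=\psi_X=\dv X-(2a+2)X^0/\tau$. Add (\ref{inner}) with $Z=\chi X$ to (\ref{outer}) with $f=\chi\psi/(p+1)$. Since $(2a+2)/(p+1)=a$, we have
$$
-\frac{\tau^{2a}}2\dv(\tau^{-2a}X)+\frac\psi{p+1}=-b\dv X,\qquad \frac{\phi W'(\phi)}{p+1}-W(\phi)=\frac{a+1}{p+1}\phi^2.
$$
Therefore
$$
\int\tau^{-2a}\Big[\chi M_X(\partial\phi)+\langle\partial\phi,\partial\chi\rangle X\phi-(X\chi)\Big(\frac12\langle\partial\phi,\partial\phi\rangle+\frac W{\tau^2}\Big)\Big]+\frac I{2(p+1)}=0,
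$$
where
$$
I=\int\tau^{-2a}\langle\partial(\phi^2),\partial(\chi\psi)\rangle+(2a+2)\tau^{-2a-2}\chi\psi\phi^2.
$$
By (\ref{lin}), the second term of $I$ integrates to $-\int\tau^{-2a}\langle\partial\psi,\partial(\chi\phi^2)\rangle$. Hence
$$
\begin{aligned}
I&=\int\tau^{-2a}\big[\psi\langle\partial(\phi^2),\partial\chi\rangle-\phi^2\langle\partial\psi,\partial\chi\rangle\big]\\
&=\int\tau^{-2a}\psi\Big[4\phi\langle\partial\phi,\partial\chi\rangle+\phi^2\Big(\Box\chi-\frac{2a}\tau\chi_\tau\Big)\Big],
\end{aligned}
$$
and (\ref{id}) follows.
\end{proof}

Identity (\ref{id}) is scaling-invariant when the coefficients of $X$ are homogeneous of degree $\sigma$. We now exhibit such fields. For $\sigma\geq0$ let
\begin{equation}\label{A}
w=1-\rho^2\sin^2\theta,\quad A(\rho)=\int_0^{\pi/2}w_+^{\sigma/2}\sin^d\theta\,d\theta,\quad P=\sigma A-\rho A'.
\end{equation}
The function $A$ is positive, nonincreasing, and locally absolutely continuous. If $\sigma>0$, then for $\rho\neq1$
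$$
P=\sigma\int_0^{\pi/2}w_+^{\sigma/2-1}\sin^d\theta\,d\theta,\qquad -A'=\sigma\rho\int_0^{\pi/2}w_+^{\sigma/2-1}\sin^{d+2}\theta\,d\theta.
$$
In this case $P$ has a positive lower bound on bounded intervals. Since $w\geq1-\rho^2$, we also have
\begin{equation}\label{AP}
0\leq-A'\leq\rho P,\qquad (1-\rho^2)P\leq\sigma A.
\end{equation}
If $\sigma=0$, then $P=0$ for $\rho<1$ and $P=\rho^{-d}(\rho^2-1)^{-1/2}$ for $\rho>1$. In both cases, taking $\rho\sin\theta$ as the variable of integration gives
\begin{equation}\label{decay}
A+P\les\rho^{-d-1}\quad\text{for }\rho\geq2.
\end{equation}

\begin{lemma}\label{field}
Let $\sigma\geq0$, let $g$ be locally absolutely continuous on $[0,\infty)$, and set
\begin{equation}\label{X}
X=\tau^\sigma A(\rho)\partial_\tau+\tau^{\sigma-1}g(\rho)Y.
\end{equation}
Then $\psi_X=\tau^{\sigma-1}(P-(d+\sigma)A)$, and this function solves (\ref{lin}) on $H$ in the sense of distributions.

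Moreover, let $\xi_r$ and $\xi_\perp$ be the radial and angular parts of a covector $\xi$ and let $\eta=\xi_0+\rho\xi_r$. Then
\begin{equation}\label{Mform}
\tau^{1-\sigma}M_X(\xi)=m_0\eta^2-2n\eta\xi_r+m_1\xi_r^2+bP|\xi_\perp|^2,
\end{equation}
where
\begin{equation}\label{coeff}
\begin{aligned}
m_0&=(1-b)P+(\sigma-1)g-\rho g',\\
2n&=2(1-b)\rho P+A'+(\sigma-1)\rho g+(1-\rho^2)g',\\
m_1&=\sigma A-(1-b)(1-\rho^2)P\geq b\sigma A.
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{field}]
Let $G=\tau^{\sigma-1}g(\rho)$. The function $\tau^{-2a-2}G$ is homogeneous of degree $-d-1$, so $\tau^{-2a-2}GY$ is divergence-free. Thus $\psi_X=\tau^{2a+2}z$, where $z=\partial_\tau(\tau^{-d}A(\rho))$. This gives the stated formula. In terms of $z$, equation (\ref{lin}) reads
\begin{equation}\label{epd}
z_{\tau\tau}+\frac{2a+4}\tau z_\tau-\Delta z=0.
\end{equation}

Let $j_\nu(t)=t^{-\nu}J_\nu(t)$, with $J_\nu$ the Bessel function. We use the classical formulas
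$$
j_\nu'=-t\,j_{\nu+1},\qquad j_\nu''+\frac{2\nu+1}tj_\nu'+j_\nu=0,
$$
and Sonine's integral \cite[\S13.47]{Wat}: for $\nu>1/2$,
$$
\int_0^\infty j_\nu\big(\sqrt{t^2+q^2}\big)\,dq=\sqrt{\pi/2}\;j_{\nu-1/2}(t).
$$
The Fourier transform of $(1-|x|^2)_+^{\sigma/2}$ is $Cj_{(d+\sigma)/2}(|k|)=Cj_{a+1}(|k|)$. By (\ref{A}), $\tau^{-d}A(\rho)$ is the integral in $\theta$ of the $L^1$-preserving dilates of this function by the factors $\tau/\sin\theta$. Its Fourier transform in $x$ is therefore
$$
C\int_0^{\pi/2}j_{a+1}(\tau|k|/\sin\theta)\,d\theta.
$$
Differentiate in $\tau$ and substitute $q=\tau|k|\cot\theta$. This yields the absolutely convergent integral
$$
\widehat z(\tau,k)=-C|k|\int_0^\infty j_{a+2}\big(\sqrt{\tau^2|k|^2+q^2}\big)\,dq=-C'|k|\,j_{a+3/2}(\tau|k|).
$$
Now (\ref{epd}) follows from the differential equation for $j_{a+3/2}$.

For (\ref{Mform}) we may take $\tau=1$. By (\ref{M}), the first term of $X$ contributes
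$$
(1-b)P\xi_0^2+bP(\xi_r^2+|\xi_\perp|^2)-A'\xi_0\xi_r.
$$
Since $b\dv(GY)=G$, the second contributes
$$
\langle\xi,\partial G\rangle\,\eta=\big[((\sigma-1)g-\rho g')\xi_0-g'\xi_r\big]\eta.
$$
Substituting $\xi_0=\eta-\rho\xi_r$ and $\rho A'=\sigma A-P$, we get (\ref{Mform}). The bound on $m_1$ follows from $(1-\rho^2)P\leq\sigma A$.
\end{proof}

The coefficients $m_1$ and $bP$ do not depend on $g$ and already have the right sign. It remains to choose $g$.

\begin{lemma}\label{positive}
There exists $\sigma_*=\sigma_*(d)\in[1/2,1)$ with the following property. For each $\sigma>\sigma_*$, there is a locally absolutely continuous $g$, with $0\leq g\les(1+\rho)^{-d-3}$, such that the field (\ref{X}) satisfies
\begin{equation}\label{coercive}
M_X(\xi)\geq\tau^{\sigma-1}\omega(\rho)|\xi|^2
\end{equation}
almost everywhere, for some continuous $\omega>0$ on $[0,\infty)$. In addition,
\begin{equation}\label{Psing}
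P\les|1-\rho|^{-1/4}\quad\text{for }1/2\leq\rho\leq2.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{positive}]
Assume $\sigma\geq1/2$. In this proof $d$ is fixed, and all constants are uniform for $\sigma$ in compact subsets of $[1/2,\infty)$.

Since $w\leq1$, we have $w_+^{\sigma/2-1}\leq w_+^{-3/4}$. With $q=\rho\cos\theta$,
$$
P\leq\frac\sigma\rho\int_0^\infty(q^2+1-\rho^2)_+^{-3/4}dq\les\rho^{-1}|1-\rho^2|^{-1/4}.
$$
This proves (\ref{Psing}).

We must make the form $m_0\eta^2-2n\eta\xi_r+m_1\xi_r^2$ positive definite, uniformly on bounded intervals of $\rho$. We define $g$ on three intervals, starting from infinity. The number $\delta\in(0,1/2)$ is chosen in the second step.

\emph{The exterior, $\rho\geq1+\delta$.} Let
$$
g(\rho)=\int_0^{\pi/2}w_+^{\sigma/2}\tan^2\theta\,\sin^d\theta\,d\theta.
$$
Then $g\les\rho^{-d-3}$ for $\rho\geq2$. Since $w\leq\cos^2\theta$, we also have $g\leq P/\sigma$.

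The expressions (\ref{coeff}) are linear in $(A,g)$, so it suffices to consider each $\theta\in(0,\pi/2)$ with $w>0$ separately. Put
$$
\mu=\sin^2\theta,\qquad \nu=\cos^2\theta,\qquad j=\sigma\nu/w\geq1/2.
$$
Replace $A$ by $w^{\sigma/2}$, $P$ by $\sigma w^{\sigma/2-1}$, and $g$ by $(\mu/\nu)w^{\sigma/2}$ in (\ref{coeff}), and multiply by $\nu w^{-\sigma/2}$. The three coefficients become
$$
\begin{aligned}
\tilde m_0&=j(1-b\nu)/\nu-\mu,\\
2\tilde n&=\rho\big(2(1-b)j-\mu\big),\\
\tilde m_1&=j\big(w+(1-b)(\rho^2-1)\big)\geq(1-b)j\nu\rho^2.
\end{aligned}
$$
Here $\tilde m_0>0$, because $j(1-b\nu)>1/4\geq\mu\nu$. Consequently
$$
4\tilde m_0\tilde m_1-4\tilde n^2\geq\rho^2\Big[4b(1-b)\mu j^2+\mu^2\big(4(1-b)j-1\big)\Big]>0.
$$
Each $\theta$ thus contributes a positive definite form. Keeping only a compact range of $\theta$ on which $w\geq1/2$, we get a lower bound which is uniform on bounded intervals.

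\emph{The neighborhood of the light cone, $|\rho-1|\leq\delta$.} Let
$$
g(\rho)=g(1+\delta)+\int_\rho^{1+\delta}|1-q|^{-3/4}dq,
$$
and write $t=|1-\rho|\leq\delta$. By (\ref{Psing}) we have $0\leq g\les\delta^{-1/4}\leq t^{-1/4}$. Then (\ref{AP}) and (\ref{coeff}) give
$$
m_0\geq\tfrac12t^{-3/4}-Ct^{-1/4},\qquad |n|\leq Ct^{-1/4},\qquad m_1\geq b\sigma A(2),
$$
with $C$ independent of $\delta$. Fix $\delta$ so small that $m_0\geq1$ and $m_0m_1\geq4n^2$ on this interval. The form is then at least $\frac12(m_0\eta^2+m_1\xi_r^2)$. A single $\delta$ works for all $\sigma\in[1/2,1]$.

\emph{The interior, $\rho\leq1-\delta$.} Continue $g$ by solving the linear equation $n=0$, that is,
$$
\big((1-\rho^2)^{\frac{1-\sigma}2}g\big)'=-(1-\rho^2)^{-\frac{1+\sigma}2}\big(2(1-b)\rho P+A'\big).
$$
The right-hand side is nonpositive by (\ref{AP}), so $g\geq0$. From (\ref{coeff}) one computes that
$$
(1-\rho^2)m_0+2\rho n=m_1+(1-2b)P+(\sigma-1)g.
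$$
Since $n=0$, it follows that
$$
(1-\rho^2)m_0\geq b\sigma A(1)+(\sigma-1)g.
$$
For $\sigma\geq1$ this is bounded below by a positive constant. For $\sigma\in[1/2,1]$, the function $g$ is bounded uniformly in $\sigma$, and $b\sigma A(1)$ is uniformly positive. Hence the same conclusion holds for $\sigma>\sigma_*$, provided that $\sigma_*<1$ is close enough to $1$.
\end{proof}

The exponent in Theorem \ref{main} is $p_*(d)=1+4/(d-2+\sigma_*)$.

\begin{observation}\label{smoothing}
The fields (\ref{X}) are continuous and belong to $W^{1,1}_{loc}(H)$, but they are not smooth. Let $X_\epsilon$ be the convolution of $X$, in $x$ only, with a nonnegative compactly supported mollifier. By homogeneity, $X_\epsilon$ is smooth in both $\tau$ and $x$. Both $M_X$ and $\psi_X$ depend linearly on $X$ and commute with translations in $x$, and so does (\ref{lin}). Thus $M_{X_\epsilon}$ and $\psi_{X_\epsilon}$ are the mollifications of $M_X$ and $\psi_X$, and Lemma \ref{identity} applies to $X_\epsilon$.
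\end{observation}

Finally, we fix the cutoffs used in both proofs. Let $\Theta(\tau)$ be smooth and nondecreasing, equal to $0$ for $\tau\leq1$ and to $1$ for $\tau\geq2$. Let $\beta\geq0$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $R\geq2$ set
$$
\vartheta(\tau)=\Theta(\tau)-\Theta(\tau/2),\quad \chi_R=\vartheta(\tau)\beta(\rho/R),\quad E_R(\phi)=\int_{\rho\leq R}J[\Theta,\phi].
$$
Note that $\vartheta\geq0$ is supported in $[1,4]$ and $\sum_{i\in\mathbb Z}\vartheta(2^i\tau)=1$. For $X$ as in (\ref{X}), scaling gives
\begin{equation}\label{split}
-\int J[\chi_R,\phi]=E_R(\phi(2\,\cdot))-E_R(\phi)-\int_{R\leq\rho\leq2R}J[\chi_R,\phi].
\end{equation}
If $g=0$, or if $g$ is given by Lemma \ref{positive}, then (\ref{decay}) implies
\begin{equation}\label{tail}
|J[\Theta,\phi]|+|J[\chi_R,\phi]|\les\rho^{-d-1}\big(1+|\partial\phi|^2+|\phi|^{p+1}\big)\quad\text{for }\rho\geq2,
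\end{equation}
uniformly in $R$. The left-hand side vanishes unless $1\leq\tau\leq4$.

\section{Solutions to equation (\ref{ss})}\label{sec_ss}

\begin{proof}[Proof of Theorem \ref{liouville}]
The function $u=\tau^{-a}U(x/\tau)$ is a $C^2$ solution on $H$, and $\phi=U(x/\tau)/\kappa$ is homogeneous of degree zero.

We first bound its growth. For $|y|\geq2$ and $r=1/|y|$, apply Lemma \ref{bound} with $h=1$ to the cone with vertex $(\tau,x)=(0,y/|y|)$. The quantity $\mathcal N$ is bounded uniformly in $y$. Rescaling by $r$, we obtain
\begin{equation}\label{growth}
\int_{1\leq\tau\leq2,\ |x-y|\leq1}|\partial\phi|^2+|\phi|^{p+1}\leq C_U|y|^{1/2}.
\end{equation}

Let $X$ be given by (\ref{X}) with $g=0$. Since $\phi\in C^1$, we can let $\epsilon\to0$ in Remark \ref{smoothing}, so (\ref{id}) holds for $X$. We use it with $\chi=\chi_R$. The first two terms on the right of (\ref{split}) cancel. By (\ref{tail}) and (\ref{growth}), the third is $O(R^{-1/2})$.

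On the other hand, $Y\phi=0$, so $\eta=0$ in (\ref{Mform}) and the integrand on the left of (\ref{id}) is nonnegative. Letting $R\to\infty$, we arrive at
$$
\int_{\R^d}m_1(|y|)\,|\partial_rU|^2+bP(|y|)\,|\nabla_\perp U|^2\,dy=0.
$$

If $p<p_S$, both weights are positive, so $U$ is constant. By (\ref{ss}), the constant is $0$ or $\pm\kappa$.

If $p=p_S$, both weights are positive for $|y|>1$. Hence $U$ equals a constant $U_\infty\in\{0,\pm\kappa\}$ on $\{|y|\geq1\}$. In this case $2(a+1)=d$, so the derivative terms in (\ref{ss}) form the Laplace--Beltrami operator of the hemisphere $\{(y,\sqrt{1-|y|^2})\}\subset S^d$. Regard $U-U_\infty$ as a function on this hemisphere and extend it by zero. The extension $\tilde U$ is in $C^2(S^d)$, satisfies $|\Delta_{S^d}\tilde U|\leq C|\tilde U|$, and vanishes on an open set. By the unique continuation theorem for this inequality \cite{Aro}, $\tilde U=0$.
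\end{proof}

\section{The blow-up profile for equation (\ref{nlw})}\label{sec_main}

\begin{proof}[Proof of Theorem \ref{main}]
Use a translation, a Lorentz transformation, and a time reversal to move $(T(x_0),x_0)$ to the origin, with new time variable
$$
\tau=\frac{T(x_0)+v\cdot(x-x_0)-t}{\sqrt{1-|v|^2}}.
$$
We still call the new space variable $x$. Let $\Omega$ be the image of $\{0<t<T(x)\}$. Then $u$ is conservative on $\Omega$, and (\ref{support}) implies that
\begin{equation}\label{cones}
\text{for each }R\text{ there is }h_R>0\text{ such that }\{0<\tau\leq h_R,\ \rho\leq R\}\subset\Omega.
\end{equation}
Write $u=\kappa\tau^{-a}\phi$ and $\phi_n(\tau,x)=\phi(2^{-n}\tau,2^{-n}x)$. On any compact subset of $H$, the function $\phi_n$ is defined and solves (\ref{phi}) for all large $n$.

\emph{Step 1: uniform bounds.} We claim that for each $y\in\R^d$
\begin{equation}\label{uniform}
\limsup_{n\to\infty}\int_{1\leq\tau\leq2,\ |x-y|\leq1}|\partial\phi_n|^2+|\phi_n|^{p+1}\leq C,
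\end{equation}
with $C$ independent of $y$.

Let $c$ be as in Lemma \ref{bound}, $h=h_{c+1}/3$, and $r=2^{-n}$. Consider the translate of $\Gamma$ with vertex $(r/2,ry)$. Its part where $\tau\geq r|y|$ lies in $\{\rho\leq c+1\}$. The remaining part lies in $\{\rho\leq c+2|y|\}$ and shrinks to the origin as $n\to\infty$. By (\ref{cones}), the translated cone is contained in $\Omega$ for large $n$.

Moreover, the region which defines $\mathcal N$ stays in a fixed compact subset of $\Omega$. Since $\sigma>s$, the last term of (\ref{boundeq}) tends to zero, and (\ref{uniform}) follows by rescaling. Shifting $n$, we see that $(\phi_n)$ is bounded in $H^1\cap L^{p+1}$ on each compact subset of $H$.

\emph{Step 2: almost monotonicity.} Let $X$ be the field of Lemma \ref{positive}. The one-dimensional Sobolev inequality along radial segments shows that multiplication by $|1-\rho|^{-1/4}$ maps $H^1_{loc}(H)$ continuously to $L^2_{loc}(H)$. By (\ref{Psing}), so does multiplication by $\psi_X$. Therefore $E_R$ is continuous on $H^1_{loc}\cap L^{p+1}_{loc}$ and bounded on bounded sets.

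Apply Lemma \ref{identity} to $X_\epsilon$, $\phi_n$, and $\chi_R$, and let $\epsilon\to0$. The fields $X_\epsilon$ converge locally uniformly. The functions $\psi_{X_\epsilon}$ converge almost everywhere and are locally bounded by $C|1-\rho|^{-1/4}$, uniformly in $\epsilon$. Hence the right-hand side of (\ref{id}) converges. On the left we use the mollified form of (\ref{coercive}). Thus, for large $n$,
\begin{equation}\label{ineq}
\int\chi_R\,\tau^{1-d}\omega(\rho)|\partial\phi_n|^2\leq-\int J[\chi_R,\phi_n].
\end{equation}

By (\ref{tail}) and (\ref{uniform}), for $2\leq R\leq R'$
\begin{equation}\label{tail2}
\limsup_{n\to\infty}\int_{R\leq\rho\leq R'}|J[\Theta,\phi_n]|+|J[\chi_R,\phi_n]|\leq\frac CR,
\end{equation}
with $C$ independent of $R$ and $R'$. Let $e_n=E_{R_n}(\phi_n)$, where $R_n\to\infty$ sufficiently slowly. Then, for each integer $R\geq2$,
\begin{equation}\label{en}
\limsup_{n\to\infty}|e_n-E_R(\phi_n)|\leq\frac CR.
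\end{equation}
In particular, $(e_n)$ is bounded.

Since $\phi_n(2\,\cdot)=\phi_{n-1}$, formulas (\ref{split}), (\ref{tail2}), and (\ref{en}) show that the right-hand side of (\ref{ineq}) is at most $e_{n-1}-e_n+C/R+o(1)$. As $R$ is arbitrary, we conclude that
\begin{equation}\label{mono}
e_n\leq e_{n-1}+o(1),
\end{equation}
and that for each compact $Q\subset H$
\begin{equation}\label{diss}
\int_Q\vartheta(\tau)|\partial\phi_n|^2\leq C_Q(e_{n-1}-e_n)+o(1).
\end{equation}

\emph{Step 3: limits without dissipation.} Suppose that $n_k\to\infty$ and
\begin{equation}\label{flat}
e_{n_k+i-1}-e_{n_k+i}\to0\quad\text{for each fixed }i\in\mathbb Z.
\end{equation}
The dyadic dilates of $\vartheta$ form a partition of unity, so (\ref{diss}) gives $\partial\phi_{n_k}\to0$ in $L^2_{loc}(H)$. By Step 1, a subsequence of $\phi_{n_k}$ converges to a constant $\gamma$ in $H^1_{loc}$ and in $L^p_{loc}$. This constant solves (\ref{phi}), so $\gamma\in\{0,\pm1\}$.

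By (\ref{outer}), $|\phi_{n_k}|^{p+1}$ tends to $\gamma^2=|\gamma|^{p+1}$ in the sense of distributions. Hence the convergence also holds in $L^{p+1}_{loc}$. By (\ref{en}), along the same subsequence
$$
e_{n_k}\to E(\gamma):=\lim_{R\to\infty}E_R(\gamma).
$$

\emph{Step 4: convergence.} We show that $(e_n)$ converges. If it does not, choose
$$
\liminf e_n<\ell<\ell'<\limsup e_n,\qquad \ell\notin\{E(0),E(\pm1)\}.
$$
There are indices $m_k<m_k'$, tending to infinity, such that
$$
e_{m_k}\leq\ell,\qquad e_n>\ell\ \text{ for }m_k<n\leq m_k',\qquad e_{m_k'}\geq\ell'.
$$
By (\ref{mono}), $m_k'-m_k\to\infty$, and $e_{m_k+i}\to\ell$ for each fixed $i\geq1$. Let $n_k=m_k+i_k$, where $i_k\to\infty$ sufficiently slowly. Then $e_{n_k}\to\ell$ and (\ref{flat}) holds. This contradicts Step 3 and the choice of $\ell$.

Consequently (\ref{flat}) holds along the whole sequence, and the distance from $\phi_n$ to $\{0,\pm1\}$ tends to zero in $H^1_{loc}\cap L^{p+1}_{loc}$. Since $\phi_{n-1}=\phi_n(2\,\cdot)$, the nearest constant $\gamma$ is eventually independent of $n$. Every scale is within a factor of two of a dyadic one, so
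\begin{equation}\label{conv}
\lambda^au(\lambda\tau,\lambda x)\to\gamma\kappa\tau^{-a}\quad\text{in }H^1_{loc}(H)\cap L^{p+1}_{loc}(H)\text{ as }\lambda\to0.
\end{equation}

\emph{Step 5: proof of (\ref{profile}).} In this step we use the original coordinates. There, (\ref{conv}) says that $u^\lambda\to\gamma\Psi_v$ in $H^1_{loc}(\{t<v\cdot x\})$. We may assume $R>1$. Choose $\epsilon_0>0$ with $(R+3\epsilon_0)|v|<1$, and a cutoff $\zeta(x)$ equal to $1$ for $|x|\leq R+\epsilon_0$ and supported in $|x|\leq R+2\epsilon_0$.

Every sequence $\lambda\to0$ has a subsequence along which, for almost every $t_1<-1$,
$$
\zeta\cdot(u^\lambda,u^\lambda_t)(t_1)\to\gamma\zeta\cdot(\Psi_v,\partial_t\Psi_v)(t_1)\quad\text{in }H^1\times L^2.
$$
Take such a $t_1\in(-1-\epsilon_0,-1)$. By fact i of Section \ref{notations}, if $t_1$ is close enough to $-1$, the solution with the limiting data exists on $[t_1,-1]$. By ii and iii, the Cauchy data of $u^\lambda$ at $t=-1$ converge to those of $\gamma\Psi_v$ on $\{|x|<R\}$. Since the sequence was arbitrary, this holds as $\lambda\to0$.

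Suppose $\gamma=0$. By ii, the solutions with the truncated data then exist up to the positive time $t_1+R+\epsilon_0$, for small $\lambda$ in the subsequence. By iii, $u^\lambda$ extends to a backward light cone which contains the origin in its interior. This contradicts the definition of $T(x_0)$. Hence $\gamma=\pm1$, and (\ref{profile}) is proved.

\emph{Step 6: differentiability.} Suppose that $T$ is not differentiable at $x_0$ with gradient $v$. By (\ref{support}), it then exceeds $T(x_0)+v\cdot(x-x_0)$ by a fixed multiple of $|x-x_0|$ along some sequence $x\to x_0$. In the coordinates $(\tau,x)$, this gives points $(-\lambda_k,y_k)\in\Omega$ with $0<\lambda_k\to0$ and $|y_k|\leq C\lambda_k$. Near the origin, $\Omega$ contains the causal past $\{|x-y_k|\leq\tau+\lambda_k\}$ of each of these points.

Let $r_k=\lambda_k/(4c)$ and consider the translate of $\Gamma$ with vertex $(-r_k,y_k)$. Where $\tau\leq r_k$, its points satisfy $|x-y_k|\leq\lambda_k/2\leq\tau+\lambda_k$, so they belong to $\Omega$. Where $\tau\geq r_k$, they satisfy $\rho\leq R'$, with $R'$ independent of $k$. By (\ref{cones}), Lemma \ref{bound} applies with a fixed $h$ and with $\mathcal N$ bounded. It gives
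$$
r_k^{\sigma-1}\int_{0<\tau\leq r_k,\ |x-y_k|\leq r_k}|u|^{p+1}\leq C.
$$
Rescale by $r_k$, recall that $y_k/r_k$ is bounded, and use (\ref{conv}) with $\gamma=\pm1$. We obtain $\int_0^1\tau^{-2a-2}d\tau<\infty$, which is false. This completes the proof.
\end{proof}

\end{document}
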